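\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\RR{\mathbb R}
\newcommand\BB{\mathbb B}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\CIc{\mathcal C_c^\infty}
\newcommand\WF{\operatorname{WF}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dv{\operatorname{div}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\ang[1]{\langle#1\rangle}

\title[Propagation outside nonsmooth convex obstacles]
{Propagation of singularities for the wave equation outside nonsmooth convex obstacles}
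\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that singularities of solutions to the Dirichlet wave equation do not creep along a strictly convex obstacle in $\RR^2$ or $\RR^3$, whatever the regularity of its boundary. A singularity leaves a boundary point exactly when one arrives there along a straight ray. This extends the theorem of Melrose and Taylor to obstacles with curved edges, vertices, or a dense set of singular points. It follows from a gain of regularity, valid for every convex obstacle, for waves which turn along the boundary. We also show that every convex obstacle has a logarithmic resonance-free region, and that every uniformly convex one has the cubic region known for smooth boundaries. In higher dimensions the same results hold when the singularities of the obstacle are no worse than edges.
\end{abstract}

\maketitle
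\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper describes the singularities of waves outside a convex obstacle whose boundary need not be smooth, piecewise smooth or stratified. The first result is that singularities never creep along a strictly convex obstacle. The second, which implies the first, is a diffractive improvement for general convex obstacles: a wave that is made to turn along the boundary gains a fixed amount of regularity. The estimates behind these theorems also give resonance-free regions.

Let $K\subset\RR^n$, $n\ge2$, be a compact convex set with $0$ in its interior. Put $\Omega=\RR^n\setminus K$ and $d(x)=\operatorname{dist}(x,K)$. We assume throughout that
\begin{equation}\label{hyp}
\begin{gathered}
\text{either $n\le3$, or at each point of $\pa K$ the outer normals}\\
\text{span a space of dimension at most two.}
\end{gathered}
\end{equation}
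In the plane and in space, then, $K$ is an \emph{arbitrary} convex body. In higher dimensions \eqref{hyp} admits all convex bodies with $\mathcal C^1$ boundary and all those whose tangent cones are half-spaces or wedges. We call $K$ \emph{strictly convex} if $\pa K$ contains no line segment. No curvature condition is implied.

Let $H$ be the nonnegative Dirichlet Laplacian on $\Omega$, and let $\Box=\pa_t^2-\Delta$. As in \cite{MVW1}, a solution of $\Box u=0$ is \emph{admissible} if
$$
u=\cos(t\sqrt H)\,u_0+\frac{\sin(t\sqrt H)}{\sqrt H}\,u_1
$$
with $u_0,u_1$ in the domain of some real power of $1+H$. Such a solution is $(1-\pa_t^2)^N$ applied to one of finite energy, so it lies in $H^{-2N}_{\rm loc}(\RR;H^1_0(\Omega))$ for some $N$.

Only time derivatives make sense up to a rough boundary, and we use them to measure regularity. We say that $u$ \emph{is $H^s$ at} a point of $\RR\times\overline\Omega$ if $\varphi u\in H^s(\RR;L^2(\Omega))$ for some $\varphi\in\CIc(\RR^{1+n})$ equal to $1$ near the point. It is \emph{regular} there if one $\varphi$ serves for all $s$. At interior points these are the usual notions of Sobolev regularity and smoothness, because $\pa_t$ is elliptic on the characteristic set.

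Over $\RR\times\Omega$ the sets $\WF(u)$ and $\WF^s(u)$ are unions of maximal null bicharacteristics, by H\"ormander's theorem \cite[\S26.1]{Ho}. The projection of one which lies in $\WF(u)$ will be called a \emph{singular ray}. By convexity a ray has at most one endpoint on the boundary. It \emph{arrives at} $(t_0,y_0)\in\RR\times\pa K$ if it has the form $\{(t_0-s,y_0+s\omega):s>0\}$ with $|\omega|=1$. It \emph{leaves} this point if it has the form $\{(t_0+s,y_0+s\omega):s>0\}$.

\begin{theorem}\label{thm:main}
Let $K$ be strictly convex, let $u$ be an admissible solution, and let $(t_0,y_0)\in\RR\times\pa K$. The following are equivalent:
\begin{enumerate}
\item $u$ is not regular at $(t_0,y_0)$;
\item a singular ray arrives at $(t_0,y_0)$;
\item a singular ray leaves $(t_0,y_0)$.
\end{enumerate}
\end{theorem}

Every singularity therefore follows a broken line with at most one vertex. A ray that strikes an edge, even tangentially, sends no singularity along the edge or along the adjacent faces. For the fundamental solution this gives the following.

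\begin{corollary}\label{cor:fund}
Let $K$ be strictly convex and $o\in\Omega$. Then $u_o=H^{-1/2}\sin(t\sqrt H)\delta_o$ is smooth near $(t,x)\in(0,\infty)\times\Omega$ unless $t$ is the length of a path from $o$ to $x$ which avoids the interior of $K$ and consists of one segment, or of two segments meeting on $\pa K$.
\end{corollary}

If $\pa K$ contains segments, then singularities can run along them and be diffracted again, as they are at successive corners of a polygon. The second theorem says that they weaken as they turn.

\begin{theorem}\label{thm:gain}
For every convex $K$ there is $\kappa>0$ with the following property. Let $\ell>0$ be such that $\pa K$ contains no segment of length $\ell$. Let $(t_0,y_0)\in\RR\times\pa K$ and $\Gamma=\{y\in\pa K:|y-y_0|\le20\ell\}$. Suppose that an admissible solution $u$ is $H^s$ at each point of $[t_0-8\ell,t_0-5\ell]\times\Gamma$, and that no singular ray arrives at $[t_0-8\ell,t_0+\ell]\times\Gamma$. Then $u$ is $H^{s+\kappa}$ at $(t_0,y_0)$.
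\end{theorem}

The essential point is that $\kappa$ does not depend on $\ell$. On a strictly convex obstacle the gain can be collected arbitrarily often in an arbitrarily short time. On any convex obstacle it gives a weak Huygens principle (Corollary~\ref{cor:huygens}).

Now let $R(\lambda)=(H-\lambda^2)^{-1}$ for $\Im\lambda>0$. We call $K$ \emph{uniformly convex} if for some $r_1$ it lies in the closed ball of radius $r_1$ about $y-r_1\omega$ whenever $\omega$ is an outer unit normal at $y\in\pa K$. Intersections of balls of bounded radius have this property. Examples are lenses, the Reuleaux tetrahedron, and all bodies of constant width.

\begin{theorem}\label{thm:res}
For every convex $K$ there are $c,C,N>0$ such that, for each $\chi\in\CIc(\RR^n)$, the operator $\chi R(\lambda)\chi$ continues holomorphically to
$$
\Re\lambda>C,\qquad|\Im\lambda|<c\log\Re\lambda,
$$
with norm on $L^2$ at most $C_\chi|\lambda|^Ne^{C_\chi|\Im\lambda|}$. If $K$ is uniformly convex, the same holds in
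$$
\Re\lambda>C,\qquad|\Im\lambda|<c(\Re\lambda)^{1/3}.
$$
\end{theorem}

The exponent $1/3$ cannot be improved, as the ball shows. We make no attempt to optimize $\kappa$ or $c$, and we treat only the Dirichlet condition. Hypothesis \eqref{hyp} is used only in Lemma~\ref{lem:dichotomy}. We do not know whether it can be dropped for $n\ge4$.

\subsection{Previous results}

For a smooth obstacle of positive curvature, Theorem~\ref{thm:main} is due to Melrose \cite{Me} and Taylor \cite{Ta}. For all smooth strictly convex obstacles it follows from the work of Melrose and Sj\"ostrand \cite{MS}. The cubic resonance-free region was obtained for analytic boundaries by Bardos, Lebeau and Rauch \cite{BLR}, and for smooth ones by Harg\'e and Lebeau \cite{HL}. See also Sj\"ostrand and Zworski \cite{SZ2,SZ3}, and Jin \cite{Ji} for the Robin condition. All of these results need a boundary with at least two derivatives.

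The rigorous form of Keller's theory of diffraction \cite{Ke} has been developed on stratified spaces. Cones were treated by Cheeger and Taylor \cite{CT} and by Melrose and Wunsch \cite{MW}. Corners were treated by Lebeau \cite{Le} in the analytic category and by Vasy \cite{Va} in the smooth one. Melrose, Vasy and Wunsch proved, on manifolds with edges \cite{MVW1} and with corners \cite{MVW2}, that diffracted singularities of nonfocusing solutions are weaker than incident ones. Their improvement concerns rays transversal to the singular stratum. At tangential rays the propagation theorems in these papers still allow singularities to glide along the stratum. Whether such gliding can be excluded, as it is at a smooth concave boundary, is asked in the introduction of \cite{Va} and is left open in \cite[\S7]{MVW1}. Theorems~\ref{thm:main} and~\ref{thm:gain} are counterparts of the missing exclusion and of the diffractive improvement for the exterior of a convex body. They need neither a stratification nor a transversality hypothesis.

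Baskin and Wunsch \cite{BW} iterated the diffractive improvement to obtain a weak Huygens principle and a logarithmic resonance-free region outside nontrapping polygons in the plane. Burq \cite{Bu} had shown that a corner can produce resonances along logarithmic curves. For rough obstacles the available tool has been the multiplier of Morawetz \cite{Mo}. It bounds the resolvent outside any star-shaped obstacle \cite{CM} and gives a resonance-free strip, but no gain of regularity. We know of no earlier proof of Theorem~\ref{thm:main}, or of a cubic region, even for the intersection of two balls in $\RR^3$.

\subsection{Proofs and plan of the paper}

There is no pseudodifferential calculus at the boundary of a general convex set, so near the boundary we work with vector fields alone. For a real vector field $X$ set
\begin{equation}\label{Q}
Q_X(u)=\int 2\Re\big(DX\,\nabla u\cdot\nabla\bar u\big)-\tfrac12(\Delta\dv X)|u|^2\,dx.
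\end{equation}
This is the form of the commutator of $-\Delta$ with $X\cdot\nabla+\frac12\dv X$. It is also, to first order, the damping produced by the complex deformation $x\mapsto x+iX(x)$. Sj\"ostrand and Zworski \cite{SZ2,SZ3} scale up to a smooth convex boundary with $X=d\nabla d$. At an edge this choice is problematic. However the field is smoothed, the second term in \eqref{Q} has the same size, $|u|^2/d^2$, as the lower bound that Hardy's inequality gives for the first, and it has no sign.

The main new idea is to use instead
$$
W=\frac{v\nabla v}{|\nabla v|^2},
$$
where $v$ is the capacitary potential of $K$, normalized to vanish on $K$. In \S\ref{sec:potential} and \S\ref{sec:field} we prove a dichotomy. At each point, either the first term of $Q_W$ is positive in every direction, in which case it dominates at high frequency, or the obstacle looks like a cylinder over a planar convex set. In the second case conformal mapping shows that Hardy's inequality wins, with a factor of two to spare. The convexity arguments draw on Gabriel \cite{Ga}, Alvarez, Lasry and Lions \cite{ALL}, and Korevaar and Lewis \cite{KL}.

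In \S\ref{sec:scaling} we use $W$ as a real Rellich multiplier in a thin layer at the boundary, and as a complex deformation outside this layer. The size of the logarithmic correction used there follows Martinez \cite{Ma}. In \S\ref{sec:layer} we deduce that a wave of frequency $1/h$ which starts within $O(h)$ of the boundary is smaller by a power of $h$ there at any fixed later time. In \S\ref{sec:escape} a commutator argument in free space extends this gain to a fixed neighborhood of the obstacle. The propagation theorems follow in \S\ref{sec:prop} by iterating the gain, in the spirit of \cite{BW}. The applications are in \S\ref{sec:app}.

\section{The capacitary potential}\label{sec:potential}

Let $\mu$ be the equilibrium measure of $K$. Put $\Phi(x)=\log|x|$ if $n=2$, and $\Phi(x)=-|x|^{2-n}$ otherwise. Let $v=\Phi*\mu-\mathrm{const}$, normalized to vanish on $K$. Each point of $\pa K$ is the vertex of a cone of fixed size in $K$. Hence $v$ is continuous, it is positive and harmonic in $\Omega$, and $v\le Cd^\gamma$ near $K$ for some $\gamma>0$. Differentiating under the integral gives
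\begin{equation}\label{outward}
\nabla v(x)\cdot\omega>0\quad\text{if }(x-y)\cdot\omega>0\text{ for all }y\in K.
\end{equation}
In particular $\nabla v\ne0$ in $\Omega$.

Fix $r_0$ so that $K$ lies in the open ball $\BB(0,r_0)$. Distant level sets of $v$ are close to spheres. We can therefore fix $s_0$ such that $D=\{v<s_0\}$ contains $\BB(0,r_0+4)$ and is a smooth bounded convex domain of positive curvature.

For $p>1$ the function $w=v^p$ satisfies
\begin{equation}\label{weq}
\Delta w=(1-1/p)\,|\nabla w|^2/w\quad\text{in }\Omega.
\end{equation}
We use the following \emph{constant rank theorem} of Korevaar and Lewis \cite{KL}. Suppose that a smooth function $w$ on a connected open set has $D^2w\ge0$ and $\Delta w=f(w,\nabla w)>0$, where $f$ is smooth and $1/f$ is convex in its first argument. Then $D^2w$ has constant rank. The theorem applies to \eqref{weq} where $w>0$ and $\nabla w\neq0$, since there $1/f$ is linear in $w$.

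\begin{lemma}\label{lem:convex}
There is $p_0$ such that for $p\ge p_0$ the function $w=v^p$ is convex on $\overline D$, and $D^2w>0$ on $\overline D\setminus K$.
\end{lemma}

\begin{proof}
Since $|\nabla v|\le Cv/d$, for large $p$ we have $w\in\mathcal C^1$ and $\nabla w=0$ on $K$. In $\Omega$ the Hessian of $w$ is a positive multiple of $D^2v+(p-1)v^{-1}\nabla v\otimes\nabla v$. For large $p$ it is therefore positive definite in a fixed neighborhood of $\pa D$. For large $p$ we also have
\begin{equation}\label{tangent}
w(x)>w(y)+\nabla w(y)\cdot(x-y),\qquad y\in\pa D,\quad x\in\overline D\setminus\{y\}.
\end{equation}
For $|x-y|$ below a fixed constant this follows from the Hessian. Otherwise $\nabla v(y)\cdot(x-y)\le-c$, and the right side is at most $w(y)(1-pc/s_0)<0$.

Following \cite{ALL}, let $w_*\le w$ be the convex envelope of $w$ on $\overline D$. It is lower semicontinuous and equals $w$ on $K\cup\pa D$. Suppose that $w_*\ne w$. Then for small $\ep>0$ the function $v+\ep v^2-w_*^{1/p}$ has its maximum at some $x_0\in D\setminus K$. Write
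$$
x_0=\sum\lambda_ix_i,\qquad w_*(x_0)=\sum\lambda_iw(x_i),\qquad\lambda_i>0,\quad\sum\lambda_i=1.
$$
Let $l$ be an affine function supporting $w_*$ at $x_0$. Then $l\le w$, with equality at every $x_i$.

If some $x_i$ lies in $K$, then $l=0$. All the $x_j$ then lie in $K$, and so does $x_0$, which is false. If some $x_i$ lies in $\pa D$, then $\nabla l-\nabla w(x_i)$ is a nonnegative multiple of the outer normal to $D$. By \eqref{tangent}, $l<w$ away from $x_i$, so $x_0=x_i$, which is also false. Thus all the $x_i$ lie in $D\setminus K$, and $\nabla w(x_i)=\nabla l$.

Put $c_i=w(x_i)/w_*(x_0)$, so that $\sum\lambda_ic_i=1$. For small $z$,
$$
\tilde w(z):=\sum\lambda_iw(x_i+c_iz)\ge w_*(x_0+z),
$$
with equality at $z=0$. Moreover $\nabla\tilde w(0)=\nabla l$, and by \eqref{weq},
$$
\Delta\tilde w(0)=(1-1/p)|\nabla l|^2\sum\frac{\lambda_ic_i^2}{w(x_i)}=(1-1/p)\frac{|\nabla l|^2}{\tilde w(0)}.
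$$
Hence $\Delta\tilde w^{1/p}(0)=0$. The function $(v+\ep v^2)(x_0+z)-\tilde w^{1/p}(z)$ has a local maximum at $z=0$, yet its Laplacian there is $2\ep|\nabla v(x_0)|^2>0$. This contradiction shows that $w$ is convex. As $D^2w>0$ near $\pa D$, the constant rank theorem gives the last assertion.
\end{proof}

Fix $p=2p_0$ and $w=v^p$. On $\overline D\setminus K$ define
$$
\nu=\frac{\nabla v}{|\nabla v|},\qquad\rho=\frac v{|\nabla v|},\qquad
\cB=\frac{vD^2v}{|\nabla v|^2}=\begin{pmatrix}-b&a^T\\a&B\end{pmatrix}.
$$
The blocks refer to the splitting $\RR\nu\oplus\nu^\perp$. Thus $B$ is $\rho$ times the second fundamental form of the level set. Since $v$ is harmonic, $b=\tr B$. The Hessian $D^2w$ is a positive multiple of $\cB+(p-1)\nu\otimes\nu$, so Lemma~\ref{lem:convex} gives
\begin{equation}\label{blocks}
B>0,\qquad b\le p-1,\qquad(a\cdot\xi)^2\le(p-1)B\xi\cdot\xi\quad(\xi\in\nu^\perp).
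\end{equation}
Convexity also gives $|\nabla w|\ge w/d$, that is, $\rho\le pd$. Combining this with the interior estimates $|\pa^\beta v|\le C_\beta vd^{-|\beta|}$, we obtain
\begin{equation}\label{symb}
\rho\asymp d,\qquad|\pa^\beta\nu|+|\pa^\beta\cB|+\rho^{-1}|\pa^\beta\rho|\le C_\beta\rho^{-|\beta|}.
\end{equation}

The next lemma is the geometric core of the paper.

\begin{lemma}\label{lem:dichotomy}
There is $c_0>0$ such that at each point of $\overline D\setminus K$ either $B\ge c_0$ or $\rho^2\Delta b\le1/3$.
\end{lemma}

\begin{proof}
Otherwise there are points $x_j$ at which $\rho^2\Delta b>1/3$ and the least eigenvalue of $B$ tends to zero. By \eqref{blocks}, $d_j=d(x_j)\to0$. We may assume that $x_j\to y\in\pa K$.

\emph{Blow-up.} Put $w_j(z)=w(x_j+d_jz)/w(x_j)$. These convex functions are locally uniformly bounded. Indeed, $K$ contains a ball about $0$, so $d((1+t)x)\ge ct$ for $x\in\Omega$ and $t\geq0$. Given $R$, take $t=C_Rd_j$ with $C_R$ large. Then $d\ge d_j$ on the segment from $x_j$ to $(1+t)x_j$ and on the ball $\BB((1+t)x_j,2Rd_j)$. By Harnack's inequality, $w\le C_R'w(x_j)$ on this ball. Since $w(x)\le w((1+t)x)$, the same bound holds on $\BB(x_j,Rd_j)$.

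Pass to a subsequence so that $w_j\to w_\infty$ locally uniformly and $(K-x_j)/d_j\to K_\infty$ locally in the Hausdorff sense. The closed convex set $K_\infty$ has distance $1$ from the origin and contains an open cone. Its complement $\Omega_\infty$ is therefore connected. The function $v_\infty=w_\infty^{1/p}$ is continuous, vanishes on $K_\infty$, and is positive and harmonic in $\Omega_\infty$. The convergence is smooth in $\Omega_\infty$, and $\nabla v_\infty\ne0$ there by \eqref{symb}. The quantities $B$ and $\rho^2\Delta b$ are invariant under our rescalings. So for $v_\infty$ the matrix $B(0)$ is singular, and $\rho^2\Delta b\ge1/3$ at $0$.

\emph{Reduction to the plane.} We claim that $w_\infty$ depends only on two orthogonal coordinates. For $n=2$ there is nothing to prove.

Let $n=3$. The nonnegative matrix $D^2w_\infty(0)$ is singular, because its block $B(0)$ is. By the constant rank theorem, $\det D^2w_\infty=0$ throughout $\Omega_\infty$. Since $w_\infty$ is the square of the convex function $v_\infty^{p_0}$, it is differentiable with zero gradient on $K_\infty$. Thus the range of $\nabla w_\infty$ has measure zero and contains $0$. The range of the gradient of a differentiable convex function contains the interior of its convex hull. So this range lies in a plane through $0$, as claimed.

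Let $n\ge4$. By \eqref{hyp} the outer normals to $K$ at $y$ lie in a plane $\Pi$. Nearest point projections converge under Hausdorff convergence. Hence each outer normal of $K_\infty$ is a limit of outer normals of $K$ at points tending to $y$, and so lies in $\Pi$. It follows that $K_\infty+\Pi^\perp=K_\infty$. A convex function that vanishes on a line is constant on all parallel lines, and the claim follows.

\emph{The planar case.} We may now take $n=2$. The set $K_\infty$ contains a sector and is not the whole plane. There is thus a conformal map $F$ from the half-plane $\{z=z_1+iz_2:z_2>0\}$ onto $\Omega_\infty$ which fixes infinity. The positive harmonic function $v_\infty\circ F$ vanishes continuously on $\RR$, so we may normalize $F$ to make it equal to $z_2$.

The level curves of $v_\infty$ are $z_1\mapsto F(z_1+iz_2)$. Their curvature times their element of length is $q\,dz_1$, where $q=-\Im(F''/F')$. Each bounds an unbounded convex set, so
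$$
q\ge0,\qquad\int q\,dz_1\le\pi.
$$
As $q$ is harmonic, it is a Poisson integral:
$$
q(z)=\frac1\pi\int\frac{z_2}{(z_1-t)^2+z_2^2}\,d\mu_0(t),\qquad\mu_0\ge0,\quad\mu_0(\RR)\le\pi.
$$
Now $|\nabla v_\infty|=1/|F'|$, so $b=z_2q$ and $\rho^2\Delta=z_2^2\Delta_z$. Writing $\varsigma=(z_1-t)^2/z_2^2$, we find
$$
\rho^2\Delta b=2z_2^2\,\pa_{z_2}q=\frac2\pi\int\frac{\varsigma-1}{(\varsigma+1)^2}\,d\mu_0(t)\le\frac14,
$$
since $(\varsigma-1)/(\varsigma+1)^2\le1/8$. This contradicts $\rho^2\Delta b\ge1/3$.
\end{proof}

\section{The scaling field}\label{sec:field}

Let $W_0=\rho\nu=v\nabla v/|\nabla v|^2$. Differentiation gives
\begin{equation}\label{DW}
\begin{gathered}
DW_0=\nu\otimes\nu+(I-2\nu\otimes\nu)\cB=\begin{pmatrix}1+b&-a^T\\a&B\end{pmatrix},\\
\dv W_0=1+2b,\qquad\nabla\rho=(1+b)\nu-a.
\end{gathered}
\end{equation}
The symmetric part of $DW_0$ is block diagonal and positive.

We extend this field to all of $\Omega$. Choose a smooth convex radial function $\phi_0$ which vanishes for $|x|\le r_0$, has positive Hessian for $|x|>r_0$, and has gradient $x$ for large $|x|$. Choose $\chi\in\CIc(\BB(0,r_0+3))$ with $0\leq\chi\leq1$ and $\chi=1$ on $\BB(0,r_0+2)$. Set
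$$
W=\chi W_0+C\nabla\phi_0,
$$
with $C$ so large that the symmetric part of $DW$ is positive on $\supp\nabla\chi$. Modify $\rho$ outside $\BB(0,r_0)$ so that it is smooth and positive on $\Omega$ and equals $1$ for large $|x|$. For $\xi\in\mathbb C^n$ put
$$
S(\xi)=\Re(DW\xi\cdot\bar\xi),
$$
and let $\zeta(x)>0$ be the least eigenvalue of $S$. Then $\zeta$ is bounded, $|\nabla\zeta|\le C/\rho$, and $\zeta$ is bounded below outside any neighborhood of $K$. From \eqref{blocks} and \eqref{DW},
\begin{equation}\label{sector}
|DW\xi|^2+|DW^T\xi|^2+|\nabla\rho\cdot\xi|^2\le CS(\xi).
\end{equation}
Near $K$ we also have $|W\cdot\xi|^2\le\rho^2S(\xi)$.

\begin{proposition}\label{prop:positive}
For $u\in\CIc(\Omega)$,
$$
Q_W(u)\ge\frac1{24}\int\Big(S(\nabla u)+\frac{|u|^2}{\rho^2}\Big)-C\int\frac{\zeta^2|u|^2}{\rho^2}.
$$
\end{proposition}

\begin{proof}
Near $K$ we have $\frac12\Delta\dv W=\Delta b$, and $\zeta\ge\min(1,c_0)$ wherever $B\ge c_0$. By Lemma~\ref{lem:dichotomy} and \eqref{symb},
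$$
\tfrac12\Delta\dv W\le(\tfrac13+C\zeta^2)\rho^{-2}.
$$
This holds away from $K$ too, since $\zeta$ is bounded below there.

Let $\psi\in\CIc(\BB(0,r_0))$ satisfy $0\le\psi\le1$ and equal $1$ near $K$. On its support $\dv(\nu/\rho)=\Delta\log v=-\rho^{-2}$. Integration by parts gives
$$
0\le\int\psi\Big|\pa_\nu u-\frac u{2\rho}\Big|^2
=\int\psi|\pa_\nu u|^2-\frac14\int\frac{\psi|u|^2}{\rho^2}+\frac12\int\frac{\pa_\nu\psi}\rho|u|^2.
$$
As $S(\nabla u)\ge\psi|\pa_\nu u|^2$, we obtain
$$
\int S(\nabla u)\ge\frac14\int\frac{|u|^2}{\rho^2}-C\int\frac{\zeta^2|u|^2}{\rho^2}.
$$
Apply this to $\frac32\int S(\nabla u)$ in \eqref{Q}, and note that $\frac38-\frac13=\frac1{24}$.
\end{proof}

We also need Rellich's inequality in a form that asks nothing of the boundary.

\begin{lemma}\label{lem:rellich}
Let $Z\in\CIc(\RR^n;\RR^n)$ satisfy $Z(y)\cdot\omega>0$ for every outer normal $\omega$ at every $y\in\pa K$. Put $\cA=Z\cdot\nabla+\frac12\dv Z$. If $u\in H^1_0(\Omega)$ and $\Delta u$ is square integrable on the part of $\Omega$ near $\supp Z$, then
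$$
Q_Z(u)\le2\Re\ang{-\Delta u,\cA u}.
$$
\end{lemma}

\begin{proof}
At each point of $\pa K$ the vector $-Z$ points into the interior of $K$. So the forward flow of $Z$ maps $\Omega$ into itself. Extend $u$ by zero, and let $u_s=e^{-s\cA}u$ be its unitary transport by this flow. Then $u_s\in H^1_0(\Omega)$ for $s\ge0$. A change of variables and an integration by parts give $\norm{\nabla u_s}^2=\norm{\nabla u}^2-sQ_Z(u)+o(s)$. On the other hand,
$$
\norm{\nabla u_s}^2-\norm{\nabla u}^2\ge2\Re\ang{\nabla u,\nabla(u_s-u)}=2\Re\ang{-\Delta u,u_s-u}.
$$
Divide by $s$ and let $s\downarrow0$, using $(u_s-u)/s\to-\cA u$ in $L^2$.
\end{proof}

\section{Complex scaling}\label{sec:scaling}

We work at frequency $\tau\ge\tau_0$, with parameters
$$
\Lambda_0\le\Lambda\le\tau^{1/4},\qquad\delta=\Lambda/\tau,\qquad\theta=\theta_0\Lambda^{-3}.
$$
A further small parameter $\ep$ appears below. We choose $\Lambda_0\ge4$ large, then $\theta_0$ and $\ep$ small, and then $\tau_0$ large. In this section the constants $C$ and $c$ depend only on $K$.

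From now on $W$ and $\rho$ denote the dilated objects
$$
(1+\delta)^{-1}W((1+\delta)x),\qquad(1+\delta)^{-1}\rho((1+\delta)x),
$$
and $S$ and $\zeta$ are changed accordingly. These are smooth on a neighborhood of $\overline\Omega$, and $\rho\asymp\min(d+\delta,1)$ on $\Omega$. The derivative bounds, \eqref{sector} and Proposition~\ref{prop:positive} hold with uniform constants. By density, the proposition now holds for all $u\in H^1_0(\Omega)$. By \eqref{outward}, $W\cdot\omega>0$ for every outer normal $\omega$ at every point of $\pa K$.

Choose $C_1$ so that $\rho\le C_1\delta$ where $d\le2\delta$, and put $\cL=\{x\in\Omega:\rho\le3C_1\delta\}$. We shall add to $W$ a correction $W_1$, which comes with a number $\sigma\ge0$. There are three cases.

\begin{itemize}
\item[(A)] $W_1=0$ and $\sigma=0$.
\item[(B)] $\Lambda=\Lambda_0$, $\sigma=\ep\log\tau$, and $W_1=\ep\tau^{-1}g(\rho/\delta)\,x$. Here $g$ is smooth and nondecreasing, $g(s)=0$ for $s\le3C_1$, and $g(s)=\log s$ for large $s$.
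\item[(C)] $K$ is uniformly convex, $\Lambda=\Lambda_0$, $\sigma=\ep^{2/3}\tau^{1/3}$, and $W_1=\ep\chi_1\nabla\phi$. Here $\phi$ is the convolution of $\frac12(d-2r)_+^2$ with a standard mollifier of radius $r=\tau^{-2/3}$. The cutoff $\chi_1\in\CIc(\RR^n;[0,1])$ equals $1$ where $d\le1$.
\end{itemize}
In each case set
$$
m=\rho^{-2}+\sigma\tau,\qquad M(\xi)=S(\xi)+\tau^{-2}m|\xi|^2.
$$
Then $m\le C\delta^{-2}$, $|DW_1|\le C$, and $W_1=0$ on $\cL$.

\begin{lemma}\label{lem:W1}
In each case there is a nonnegative Hermitian form $T$, depending on $x$, such that
\begin{gather}
|\nabla^2W_1|^2+|\nabla^3W_1|\le C\ep^{1/3}m,\label{a}\\
\Re(DW_1\xi\cdot\bar\xi)\ge T(\xi)-C\ep M(\xi),\label{b}\\
|DW_1\xi|^2+|DW_1^T\xi|^2\le C(M+T)(\xi),\label{b2}\\
M(\xi)\le C\big(S(\xi)+T(\xi)+\tau^{-2}\rho^{-2}|\xi|^2\big).\label{c}
\end{gather}
\end{lemma}

\begin{proof}
In case (A) take $T=0$.

In case (B) take $T(\xi)=\ep\tau^{-1}g(\rho/\delta)|\xi|^2$. The derivatives of $g(\rho/\delta)$ of order $j\ge1$ are $O(\rho^{-j})$ and are supported in a fixed compact set. Since $\tau\rho\ge c$, this gives \eqref{a}. By \eqref{sector}, the error in \eqref{b} is at most $C\ep\tau^{-1}\rho^{-1}|\xi|S(\xi)^{1/2}\le C\ep M(\xi)$. The bound $|DW_1|\le C\ep\tau^{-1}(\log\tau+\rho^{-1})$ gives \eqref{b2}. For \eqref{c}, note that $\rho^{-2}\ge\sigma\tau$ where $\rho\le\tau^{-2/3}$, while $g(\rho/\delta)\ge\frac14\log\tau$ elsewhere.

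In case (C) take $T=\ep\chi_1D^2\phi$. The function $\frac12(d-2r)_+^2$ is half the squared distance to a convex set, so its Hessian lies between $0$ and $I$. Hence $0\le D^2\phi\le I$ and $|\nabla^{2+j}\phi|\le Cr^{-j}$. Also $S$ is bounded below on $\supp\nabla\chi_1$, and $\sigma\tau=\ep^{2/3}r^{-2}$. This gives \eqref{a}--\eqref{b2}.

To prove \eqref{c}, let $d(x)>2r$, let $y$ be the nearest point of $K$, and put $\omega=(x-y)/|x-y|$. Uniform convexity gives $d(z)\ge|z-y+r_1\omega|-r_1$, with equality at $z=x$. Comparing Hessians, we find that the Hessian of $\frac12(d-2r)_+^2$ is at least $(d-2r)/(r_1+d)$ at almost every such $x$. So $D^2\phi\ge cd$ where $4r\le d\le1$. In this region
$$
\ep d+\tau^{-2}d^{-2}\ge\ep^{2/3}\tau^{-2/3}=\sigma/\tau,
$$
and \eqref{c} follows. Where $d\le4r$ we have $\rho^{-2}\ge c\sigma\tau$. Where $d\ge1$ the form $S$ is bounded below.
\end{proof}

Let $\chi=\chi_0(\rho/(C_1\delta))$, where $\chi_0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Split $\theta(W+W_1)$ as $Z+Y$, with
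$$
Z=\theta\chi W,\qquad Y=\theta\big((1-\chi)W+W_1\big).
$$
Extend $Z$ smoothly, and $Y$ by zero, to $K$. From the bounds above,
\begin{equation}\label{Ybounds}
\begin{gathered}
|DY|\le C\theta,\qquad|\nabla^2Y|^2\le C\theta^2m,\qquad|\nabla^3Y|\le C\theta m,\\
|DY\xi|^2+|DY^T\xi|^2\le C\theta^2(M+T)(\xi).
\end{gathered}
\end{equation}
The Laplacian on the contour $\{x+iY(x)\}$, acting on half-densities, is $-P$, where
$$
P=-\dv G\nabla+V,\qquad G=(I+iDY)^{-1}(I+iDY^T)^{-1},\qquad V=j^{-1}\dv(G\nabla j),
$$
and $j=\det(I+iDY)^{1/2}$. With the Dirichlet condition, $P$ equals its transpose. Expanding in powers of $DY$ and using \eqref{Ybounds}, we get
\begin{equation}\label{expand}
\begin{aligned}
G\xi\cdot\bar\xi&=|\xi|^2-2i\Re(DY\xi\cdot\bar\xi)+O(\theta^2)(M+T)(\xi),\\
V&=\tfrac i2\Delta\dv Y+O(\theta^2m).
\end{aligned}
\end{equation}

Write $1_\delta$ for multiplication by the indicator function of $\{0<d<\delta\}$. The next lemma is the usual complex scaling argument \cite{SZ1}, \cite[\S4.5]{DZ}. The boundary plays no role in it, because $Y=0$ where $d\le2\delta$.

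\begin{lemma}\label{lem:fredholm}
In the sector $-c\theta<\arg\lambda\le\pi/2$, the operator $P-\lambda^2:H^1_0\to H^{-1}$ is Fredholm of index zero, and $1_\delta(P-\lambda^2)^{-1}1_\delta$ is the meromorphic continuation of $1_\delta R(\lambda)1_\delta$.
\end{lemma}

\begin{proof}
The matrix $G$ is close to $I$, so $P+k^2$ is coercive for large $k$. Outside a compact set, $P=-(1+ic_1)^{-2}\Delta$ with $\arctan c_1\ge c\theta$. Patching the resolvent of this constant coefficient operator with $(P+k^2)^{-1}$ shows that $P-\lambda^2$ is Fredholm in the sector. It is invertible at $\lambda=ik$, so the index is zero and the inverse is meromorphic.

Define $P_z$ by replacing $iY$ with $zY$, for $|z|<2$. For large $k$ the operator $1_\delta(P_z+k^2)^{-1}1_\delta$ is holomorphic in $z$. For real $z$ it equals $1_\delta R(ik)1_\delta$, since $x\mapsto x+zY(x)$ is then a diffeomorphism of $\Omega$ fixing the layer. The equality persists at $z=i$, and extends to all $\lambda$ by continuation.
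\end{proof}

Define
$$
\norm u_*^2=\int(M+T)(\nabla u)+m|u|^2.
$$

\begin{proposition}\label{prop:scaled}
Let $\lambda=\tau$ or $\lambda=\tau+i$. In each of the three cases, if $u\in H^1_0(\Omega)$ and $(P-\lambda^2)u=f\in L^2$, then
$$
\norm u_*\le C\theta^{-1}\norm{m^{-1/2}f}.
$$
\end{proposition}

\begin{proof}
Put $\cF=\norm{m^{-1/2}f}$. We bound $Q_W+Q_{W_1}$ from below and then from above.

\emph{Lower bound.} Let $\psi$ be a bounded real Lipschitz function, and pair the equation with $\psi^2u$. Since $G$ is close to $I$ and $V-\lambda^2$ is close to $-\tau^2$, we obtain
\begin{equation}\label{elliptic}
\begin{aligned}
\norm{\psi\nabla u}&\le C\big(\tau\norm{\psi u}+\norm{u\nabla\psi}+\tau^{-1}\norm{\psi f}\big),\\
\tau\norm{\psi u}&\le C\big(\norm{\psi\nabla u}+\norm{u\nabla\psi}+\tau^{-1}\norm{\psi f}\big).
\end{aligned}
\end{equation}
Recall that $\rho^{-1}\le m^{1/2}\le C\tau/\Lambda$. Use the first inequality with $\psi=1/\rho$, and the second with $\psi=m^{1/2}$ and $\psi=\zeta$. This gives
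\begin{align*}
\tau^{-1}\norm{\rho^{-1}\nabla u}&\le C(\norm{u/\rho}+\cF),\\
\norm{m^{1/2}u}&\le C\big(\tau^{-1}\norm{m^{1/2}\nabla u}+\norm{u/\rho}+\cF\big),\\
\norm{\zeta u/\rho}&\le C\Lambda^{-1}\tau\norm{\zeta u}\le C\Lambda^{-1}(\norm u_*+\cF).
\end{align*}
In the last line we used $\zeta^2|\xi|^2\le CS(\xi)$. The first two lines and \eqref{c} give
$$
\norm u_*^2\le C\int\big((S+T)(\nabla u)+\rho^{-2}|u|^2\big)+C\cF^2.
$$
By \eqref{a} and \eqref{b}, $Q_{W_1}(u)\ge2\int T(\nabla u)-C\ep^{1/3}\norm u_*^2$. The third line bounds the negative term in Proposition~\ref{prop:positive}. Hence, for $\Lambda_0$ large and $\ep$ small,
\begin{equation}\label{lower}
Q_W(u)+Q_{W_1}(u)\ge c\norm u_*^2-C\cF^2.
\end{equation}

\emph{The complex part.} Take the imaginary part of $\ang{f,u}$. By \eqref{expand} and $\Im\lambda^2\ge0$,
\begin{equation}\label{QY}
Q_Y(u)\le\cF\norm u_*+C\theta^2\norm u_*^2.
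\end{equation}

\emph{The real part.} On $\cL$ we have $\rho\asymp\delta$ and $m\asymp\delta^{-2}$. With $\cA$ as in Lemma~\ref{lem:rellich}, it follows that
$$
\norm u_\cL+\tau^{-1}\norm{\nabla u}_\cL\le C\delta\norm u_*,\qquad
\norm f_\cL\le C\delta^{-1}\cF,\qquad
\norm{\cA u}\le C\theta\Lambda\delta\norm u_*.
$$
Write $-\Delta u=f+\lambda^2u-(P+\Delta)u$. On $\supp Z$, the last term vanishes unless $C_1\delta\le\rho\le2C_1\delta$, and there $d\ge2\delta$. In that region the coefficients of $P+\Delta$ of order $2,1,0$ are $O(\theta)$, $O(\theta/\delta)$ and $O(\theta/\delta^2)$. Interior elliptic estimates on balls of radius $c/\tau$ give
$$
\norm{(P+\Delta)u}_{\supp Z}\le C\theta\big(\norm f_\cL+\tau^2\norm u_\cL\big)\le C\theta\big(\delta^{-1}\cF+\tau^2\delta\norm u_*\big).
$$
Since $\ang{u,\cA u}$ is purely imaginary,
$$
|\Re\ang{\lambda^2u,\cA u}|\le2\tau\norm u_\cL\norm{\cA u}\le C\theta\Lambda^3\tau^{-1}\norm u_*^2.
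$$
Lemma~\ref{lem:rellich} now gives
\begin{equation}\label{QZ}
Q_Z(u)\le C\theta\Lambda\cF\norm u_*+C\theta\big(\theta\Lambda^3+\Lambda^3\tau^{-1}\big)\norm u_*^2.
\end{equation}

Here $\theta\Lambda^3=\theta_0$ and $\Lambda^3\tau^{-1}\le\tau^{-1/4}$. Add \eqref{QY} and \eqref{QZ}, and use $Q_Y+Q_Z=\theta(Q_W+Q_{W_1})$ together with \eqref{lower}. For $\theta_0$ small and $\tau_0$ large we obtain $\theta\norm u_*^2\le C\cF\norm u_*+C\theta\cF^2$, which proves the proposition.
\end{proof}

By Lemma~\ref{lem:fredholm}, $P-\lambda^2$ is invertible for these values of $\lambda$. The numbers $\Lambda_0$, $\theta_0$ and $\ep$ are now fixed, and constants may depend on them.

\section{The boundary layer}\label{sec:layer}

\begin{proposition}\label{prop:layer}
There is $\alpha\in(0,1)$ such that for $\lambda=\tau+i$, $\tau\ge\tau_0$ and $\Lambda_0\le\Lambda\le\tau^{1/4}$,
\begin{gather}
\norm{1_{\Lambda/\tau}R(\lambda)1_{\Lambda/\tau}}\le C\Lambda^5\tau^{-2},\qquad
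\norm{R(\lambda)1_{\Lambda/\tau}}\le C\Lambda^{5/2}\tau^{-3/2},\label{kato}\\
\norm{1_{\Lambda_0/\tau}(\pa_\lambda R)(\lambda)1_{\Lambda_0/\tau}}\le C\tau^{-2-\alpha}.\label{deriv}
\end{gather}
\end{proposition}

\begin{proof}
In case (A), Proposition~\ref{prop:scaled} gives $\norm{u/\rho}\le C\Lambda^3\norm{\rho f}$. With Lemma~\ref{lem:fredholm}, this is the first bound in \eqref{kato}. The second follows from the identity $2\tau\norm{R(\lambda)f}^2=\Im\ang{R(\lambda)f,f}$.

For \eqref{deriv} use case (B). Let $f=1_\delta f$, $u=(P-\lambda^2)^{-1}f$ and $\tilde u=\rho^\alpha u$. Then $(P-\lambda^2)\tilde u=\rho^\alpha f+[P,\rho^\alpha]u$. Since $|\nabla G|\le C/\rho$,
$$
|[P,\rho^\alpha]u|\le C\alpha\big(\rho^{-1}|\nabla\rho\cdot G\nabla\tilde u|+\rho^{-2}|\tilde u|\big).
$$
By \eqref{sector} and \eqref{Ybounds}, $|\nabla\rho\cdot G\xi|^2\le C(M+T)(\xi)$. So $\norm{m^{-1/2}[P,\rho^\alpha]u}\le C\alpha\norm{\tilde u}_*$. For small $\alpha$, depending only on $K$, this term can be absorbed in Proposition~\ref{prop:scaled}. We obtain
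$$
\norm{m^{1/2}\rho^\alpha u}\le C\norm{m^{-1/2}\rho^\alpha f}\le C\tau^{-1-\alpha}\norm f.
$$
Now $m^{1/2}\rho^\alpha\ge(\rho^{-2}+\tau)^{1/2}\rho^\alpha\ge\tau^{(1-\alpha)/2}$. Hence
$$
\norm{(P-\lambda^2)^{-1}1_\delta}\le C\tau^{-(3+\alpha)/2}.
$$
The same bound holds for the transpose $1_\delta(P-\lambda^2)^{-1}$. Finally, with $P$ and $\delta$ held fixed, $1_\delta\pa_\lambda R\,1_\delta=2\lambda1_\delta(P-\lambda^2)^{-2}1_\delta$.
\end{proof}

We now pass to the time domain. The \emph{forward solution} with source $f$ is the solution of $\Box u=f$ with the Dirichlet condition which vanishes for $t\ll0$. Decompose functions of $t$ into the exponentials $e^{-it\tau}$, and let $\cR$ be the Fourier multiplier $R(\tau+i)$ on $L^2(\RR\times\Omega)$. Then $e^t\cR f$ is the forward solution with source $e^tf$.

Fix $\beta\in\CIc((\frac12,2))$. For small $h>0$ let $\beta_h$ be the multiplier $\beta(h\tau)$, and set
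$$
\cR_h=\beta_h\cR,\qquad L=\{0<d<2h\},\qquad\varpi=(1+d/h)^{-6}.
$$
The spectral theorem, \eqref{kato} and its transpose give
\begin{equation}\label{apriori}
\norm{\cR_h}\le Ch,\qquad\norm{\cR_h1_L}+\norm{\varpi\cR_h}\le Ch^{3/2},\qquad\norm{\varpi\cR_h1_L}\le Ch^2.
\end{equation}
Here one sums \eqref{kato} over the dyadic layers $d\asymp\Lambda h$ with $\Lambda\le h^{-1/5}$. Beyond these layers $\varpi\le Ch$, and the first bound suffices.

\begin{lemma}\label{lem:layergain}
If $I$ and $J$ are disjoint compact time intervals, then
$$
\norm{1_{J\times L}\cR_h1_{I\times L}}\le C_{I,J}h^{2+\alpha}.
$$
\end{lemma}

\begin{proof}
The operator $1_L\cR_h1_L$ is convolution in time with an operator-valued kernel $k(t)$. By \eqref{kato} and \eqref{deriv}, the derivative of its multiplier is $O(h^{2+\alpha})$. So the Fourier transform of $tk(t)$ has this size. Choose $\varphi\in\CIc(\RR\setminus\{0\})$ equal to $1$ on $J-I$. We may replace $k$ by $\varphi k=(\varphi/t)\,tk$. Since $\varphi/t$ has an integrable Fourier transform, the multiplier of $\varphi k$ is $O(h^{2+\alpha})$ as well.
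\end{proof}

\section{Escape from the obstacle}\label{sec:escape}

Suppose that $\pa K$ contains no segment of length $\ell$, and put $K_r=\{d\le r\}$. For all small $r>0$,
\begin{equation}\label{chord}
\text{every segment of length $\ell$ in $K_r$ meets the interior of $K$.}
\end{equation}
Otherwise a limit of such segments would lie in $\pa K$. Fix such an $r$. Below, $I$ and $J$ are compact intervals, and constants may depend on $\ell$, $r$, $I$ and $J$. The exponent $\alpha$ does not.

The following lemma says that a wave found near the obstacle must have been in the layer $L$ a short time before. Its proof uses only the semiclassical calculus in $\RR^{1+n}$ \cite{Zw}.

\begin{lemma}\label{lem:escape}
Let $\min J-\max I\ge2\ell$ and $J'=J+[-\frac32\ell,\frac12\ell]$. If $f\in L^2$ is supported in $I\times K_r$ and $u=\cR_hf$, then
$$
\norm u_{J\times K_r}^2\le C\Big(h^{-1}\norm u_{J'\times L}\norm{\varpi u}+\norm{\varpi u}^2+h\norm u^2+h^4\norm f^2\Big).
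$$
\end{lemma}

\begin{proof}
Call a function negligible if its $L^2$ norm is $O(h^\infty)\norm f$, and a number negligible if it is $O(h^\infty)\norm f^2$. The kernel of $\beta_h$ is rapidly decreasing on the scale $h$. So $\beta_hf$ is negligible outside any neighborhood of $I$, and $u$ is negligible for $t\le\min I-\frac12$.

Choose $\chi_h(x)$ equal to $1$ where $d\le h$, supported in $\{d<2h\}$, with derivatives of order $j$ of size $O(h^{-j})$. Choose $\vartheta\in\CIc(\RR)$ equal to $1$ on $[\min I-2,\max J+\ell]$. Let
$$
U=\vartheta(t)e^t(1-\chi_h)u,
$$
extended by zero to $\RR^{1+n}$. Where $\vartheta=1$ we have $h^2\Box U=F_1+F_2$, with
$$
F_1=h^2e^t(1-\chi_h)\beta_hf,\qquad F_2=h^2e^t\big(2\dv(u\nabla\chi_h)-u\Delta\chi_h\big).
$$

Let $p=|\xi|^2-\tau^2$ be the semiclassical symbol of $h^2\Box$. Consider a point $q$ of $\{p=0,\ \frac12\le\tau\le2\}$ over $(t_0,x_0)\in J\times K_r$. Its backward bicharacteristic projects to $(t_0-s,x_0-s\omega)$, $s\ge0$. We stop it at $s=s_1$, chosen as follows.

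If $x_0-s\omega$ is in the interior of $K$ for some $s\in(0,\ell]$, let $s_1$ be such a value. If not, then by \eqref{chord} and the convexity of $K_r$, the point $x_0-s\omega$ lies outside $K_r$ for all $s\ge\ell$. In this case choose $s_1$ so that $t_0-s_1=\min I-1$. In both cases $U$ is negligible near the far end of the segment. Also, a thin neighborhood of the segment meets $\RR\times K_r$ only at times in $J'$.

Integrating along the Hamilton field $H_p$, we find real symbols $a,b,e\in\CIc$, supported over this neighborhood, with
$$
H_pa=b^2+e,\qquad b(q)\ne0,
$$
and with $e$ supported near the far end. Let $A$, $B$, $E$ be their Weyl quantizations. The commutator of $h^2\Box$ with $A$ gives
$$
\norm{BU}^2\le|\ang{EU,U}|+2h^{-1}|\ang{h^2\Box U,AU}|+Ch\norm U^2.
$$
By pseudolocality, $\ang{EU,U}$ and $\ang{F_1,AU}$ are negligible, as is the contribution from the region where $\vartheta\ne1$. Up to a negligible number,
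$$
|\ang{F_2,AU}|\le C\norm u_{J'\times L}\big(\norm{AU}_{\RR\times L}+\norm{h\nabla AU}_{\RR\times L}\big).
$$
The kernels of $A$ and $h\nabla A$ are $O(h^{-n-1}(1+|z-z'|/h)^{-N})$ for every $N$, where $z=(t,x)$. If $x\in L$, then $|x-x'|\ge d(x')-2h$. By Schur's test the last factor is at most $C\norm{\varpi u}$. Thus $\norm{BU}^2$ satisfies the bound in the lemma.

Finitely many such operators $B_j$ have elliptic sets which cover $\{p=0,\ \frac12\le\tau\le2\}$ over $J\times K_r$. Up to a negligible function, $U$ has semiclassical time frequency in a compact subset of $(\frac12,2)$. At these frequencies $h^2\Box$ is elliptic off $\{p=0\}$, including as $|\xi|\to\infty$. Near $J\times K_r$ the function $F_1$ is negligible, and the semiclassical $H^{-1}$ norm of $F_2$ is at most $C\norm u_{\RR\times L}\le C\norm{\varpi u}$. The elliptic estimate gives
$$
\norm U_{J\times K_r}\le C\sum\norm{B_jU}+C\norm{\varpi u}+Ch\norm u+O(h^\infty)\norm f.
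$$
Since $\norm{\chi_hu}\le C\norm{\varpi u}$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:smoothing}
Put $\kappa=\alpha/5$, and let $\min J-\max I>4\ell$. If $f\in H^{s-1}(\RR;L^2(\Omega))$ is supported in $I\times K_r$, then the forward solution with source $f$ is $H^{s+\kappa}$ at each boundary point whose time lies in the interior of $J$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:escape} twice. First let $I_1,J_1$ be intervals with $\min J_1-\max I_1\ge2\ell$, and let the source be supported in $I_1\times L$. By \eqref{apriori} and Lemma~\ref{lem:layergain},
$$
\norm{1_{J_1\times K_r}\cR_h1_{I_1\times L}}^2\le C(h^{-1}h^{2+\alpha}h^2+h^4)\le Ch^{3+\alpha}.
$$
The operator $\cR_h$ is its own transpose for the bilinear pairing $\int f(t,x)g(-t,x)$. So, under the same condition on the intervals,
$$
\norm{1_{J_1\times L}\cR_h1_{I_1\times K_r}}\le Ch^{(3+\alpha)/2}.
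$$
Now let the source be supported in $I\times K_r$. The last bound applies with $I_1=I$ and $J_1=J'$. Lemma~\ref{lem:escape} and \eqref{apriori} then give
\begin{equation}\label{fullgain}
\norm{1_{J\times K_r}\cR_h1_{I\times K_r}}^2\le C(h^{-1}h^{(3+\alpha)/2}h^{3/2}+h^3)\le Ch^{2+\alpha/2}.
\end{equation}
This also holds with $I$ slightly enlarged.

Replace $f$ by $e^{-t}f$ and decompose dyadically in time frequency. Negative frequencies are treated by complex conjugation. Let $\tilde\beta\in\CIc((\frac12,2))$ equal $1$ on $\supp\beta$. Then $\cR_hf=\cR_h\tilde\beta_hf$. The function $\tilde\beta_hf$ has $L^2$ norm $O(h^{s-1})$, and is $O(h^\infty)$ outside the enlarged interval. By \eqref{fullgain}, $\norm{\cR_hf}_{J\times K_r}=O(h^{s+\alpha/4})$. Multiply by a cutoff in time supported in $J$, and sum over dyadic $h$. The sum lies in $H^{s+\kappa}(\RR;L^2(K_r\cap\Omega))$.
\end{proof}

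\section{Propagation theorems}\label{sec:prop}

\begin{proof}[Proof of Theorem~\ref{thm:gain}]
Let $I=[t_0-7\ell,t_0-6\ell]$ and $J=[t_0-\ell,t_0+\ell]$. Choose a smooth function $\chi(t)$ equal to $0$ before $I$ and $1$ after $I$. Choose $\varphi\in\CIc(\BB(y_0,10\ell))$ equal to $1$ on $\BB(y_0,9\ell)$, and set
$$
f=\varphi\,\Box(\chi u)=\varphi(2\chi'\pa_tu+\chi''u).
$$
By finite speed of propagation, $u$ agrees on $J\times\BB(y_0,\ell)$ with the forward solution with source $f$.

The set of points at which $u$ is $H^s$ is open. By compactness we can choose $r$ so small that \eqref{chord} holds and $u$ is $H^s$ at each point of $\RR\times\overline\Omega$ in $I\times(K_r\cap\supp\varphi)$. Let $\psi\in\CIc(\RR^n)$ be supported in $K_r$ and equal $1$ near $K$. Then $\psi f\in H^{s-1}(\RR;L^2)$. By Proposition~\ref{prop:smoothing}, the forward solution with source $\psi f$ is $H^{s+\kappa}$ at $(t_0,y_0)$.

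It remains to treat $f_2=(1-\psi)f$. This is a distribution with compact support in $\RR\times\Omega$, and $\WF(f_2)\subset\WF(u)$. Let $u_2$ be the forward solution of $\Box u_2=f_2$ in the whole of $\RR^{1+n}$. Its singularities lie on the forward rays issuing from $\WF(f_2)$. Suppose that one of these rays meets $K$ at a time not later than $t_0+\ell$. Until it first does so, it is a singular ray of $u$. It then arrives at a boundary point within distance $18\ell$ of $y_0$, contrary to hypothesis. Thus $u_2$ is smooth near $(-\infty,t_0+\ell]\times K$.

Choose $\psi_2(x)$ equal to $1$ near $K$, with support so close to $K$ that $\psi_2f_2=0$ and $\psi_2u_2$ is smooth for $t\le t_0+\ell$. Then $(1-\psi_2)u_2$ vanishes near the boundary, and
$$
\Box\big((1-\psi_2)u_2\big)=f_2+[\Delta,\psi_2]u_2.
$$
The last term is smooth for $t\le t_0+\ell$. By the energy estimate, applied to its time derivatives, the forward Dirichlet solution with this source is regular at $(t_0,y_0)$. Hence so is the one with source $f_2$.
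\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $u$ is regular at $(t_0,y_0)$, then it is smooth at nearby interior points, and no singular ray arrives at or leaves $(t_0,y_0)$. By time reversal, it remains to prove that $u$ is regular at $(t_0,y_0)$ if no singular ray arrives there.

For each $\eta>0$ there is a neighborhood $\cO_\eta$ of $(t_0,y_0)$ in $\RR^{1+n}$ such that no singular ray contains a segment
$$
\{(t-s,x+s\omega):0<s\le\eta\}\quad\text{with }(t,x)\in\cO_\eta.
$$
Otherwise such segments would converge to one ending at $(t_0,y_0)$ and avoiding the interior of $K$. By strict convexity the limit would lie over $\Omega$ for $s>0$. As $\WF(u)$ is closed, it would be part of a singular ray arriving at $(t_0,y_0)$.

In particular no singular ray arrives at any boundary point of the open set $\cO_1$. Suppose that $u$ is $H^s$ at all the boundary points of $\cO_1$, as it is for some $s$. At each of them we can apply Theorem~\ref{thm:gain} with a sufficiently small $\ell$. We conclude that $u$ is $H^{s+\kappa}$ at all of them. By induction, $u$ is $H^s$ at these points for every $s$.

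Now choose $\eta$ small, and shrink $\cO_\eta$ so that its $2\eta$-neighborhood lies in $\cO_1$. A singular ray through $\cO_\eta$ must have left a boundary point of $\cO_1$. For each $s$ the solution is $H^s$ near that point, so by H\"ormander's theorem the ray does not meet $\WF^s(u)$. Therefore $u$ is $H^s$ at every point of $\cO_\eta\cap(\RR\times\overline\Omega)$, for every $s$. This shows that $u$ is regular at $(t_0,y_0)$.
\end{proof}

\section{Applications to fundamental solutions and resonances}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:fund}]
The solution $u_o$ is admissible. For $|t|<d(o)$ it is the free fundamental solution and vanishes near the boundary. Follow a singular ray backward from $(t,x)$. If it stays in $\Omega$ down to time zero, it reaches $o$. Otherwise it has left a boundary point $(t_1,y)$ with $t_1>0$. By Theorem~\ref{thm:main} a singular ray arrives at this point. That ray lies in $\Omega$ at all earlier times, so it is at $o$ at time zero.
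\end{proof}

\begin{corollary}\label{cor:huygens}
For every convex $K$ there is $C>0$ with the following property. Let $u$ be a solution of finite energy with compactly supported Cauchy data, and let $\mathcal K\subset\overline\Omega$ be compact. Then there is $T$ such that, for all $s\ge0$, the solution is $H^s$ on $[T+Cs,\infty)\times\mathcal K$.
\end{corollary}

\begin{proof}
A ray which arrives at the boundary at a late time was outside the support of the data at time zero, so it is not singular. Theorem~\ref{thm:gain}, with $\ell$ larger than the diameter of $K$, then shows that the regularity on the boundary increases by $\kappa$ in each further time $8\ell$. A singular ray which meets $\mathcal K$ at a late time $t$ must have left the boundary after time $t-\max_{\mathcal K}d-\operatorname{diam}K$. H\"ormander's theorem carries the regularity along it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
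Use case (B) for a general obstacle and case (C) for a uniformly convex one. In both, $\theta$ is a fixed constant. If $|\lambda-\tau|\le c\sigma$, then $|\lambda^2-\tau^2|\le3c\,\sigma\tau\le3c\,m$. For small $c$, the estimate of Proposition~\ref{prop:scaled} at the real point $\tau$ therefore persists throughout this disc. The disc lies in the sector of Lemma~\ref{lem:fredholm}. So $1_\delta R(\lambda)1_\delta$ is holomorphic in it, with norm $O(\tau^{-2})$.

To pass to a fixed cutoff, choose $\psi$ equal to $1$ near $K$, supported in $\{d<\delta\}$, with derivatives of order $j$ of size $O(\tau^j)$. Let $R_0(\lambda)$ be the free resolvent. For $\Im\lambda>0$ and compactly supported $f\in L^2(\Omega)$,
\begin{align*}
Rf&=(1-\psi)R_0f+Rg,\qquad g=\psi f-[\Delta,\psi]R_0f,\\
Rg&=\psi Rg+R_0\big((1-\psi)g+[\Delta,\psi]Rg\big).
\end{align*}
Since $g$ is supported in the layer, these identities express $\chi R\chi$ in terms of $R_0$ and $1_\delta R1_\delta$. Between compactly supported cutoffs, $R_0(\lambda)$ is holomorphic in the disc and maps $L^2\to H^1$ and $H^{-1}\to L^2$ with norm $O(|\lambda|^Ne^{C|\Im\lambda|})$. So $\chi R(\lambda)\chi$ continues to the disc with the stated bound. As $\tau$ varies, the discs cover the region in the theorem, since $\sigma=\ep\log\tau$ in case (B) and $\sigma=\ep^{2/3}\tau^{1/3}$ in case (C).
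\end{proof}

\end{document}
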